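\documentclass[11pt]{amsart}
\usepackage{palatino}
\usepackage{amsfonts,amssymb}
\usepackage[breaklinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\def\PP{{\mathbf P}}
\def\OO{\mathcal{O}}
\def\cM{\mathcal{M}}
\def\cE{\mathcal{E}}
\def\cF{\mathcal{F}}
\def\cG{\mathcal{G}}
\def\cV{\mathcal{V}}
\def\mm{\overline{\mathcal{M}}}
\def\cc{\overline{\mathcal{C}}}
\def\dd{\mathbf{d}}
\def\ch{\mathrm{ch}}

\begin{document}
\title{The slope of the moduli space of curves of genus $14$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

Much of what is known about the Kodaira dimension of moduli spaces of curves, with or without extra structure, rests on estimates for the \emph{slope}
$$s(\mm_g):=\inf\Bigl\{\frac ab:\ a,b>0 \ \mbox{ and }\ a\lambda-b\delta \mbox{ is effective}\Bigr\}$$
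introduced by Harris and Morrison \cite{HMo}. Here $\lambda$ is the Hodge class and $\delta=\sum_i\delta_i$ is the total boundary. The space $\mm_g$ is of general type when $s(\mm_g)<13/2$, and Farkas and Verra \cite{FV1} showed that the degree $g$ universal Jacobian has Kodaira dimension $3g-3$ when $s(\mm_g)<7$. New estimates for the slope have recently led to the uniruledness of $\mm_{16}$, see \cite{FV2}, and to a proof that $\mm_{19}$ and $\mm_{20}$ are of general type \cite{F2}. Its order of magnitude for large $g$ has been found in \cite{BG}.

The published exact values, however, stop at genus $11$, see \cite{HMo}, \cite{CR}, \cite{Ta}, \cite{FP}. This is the last genus in which the sections of $K3$ surfaces fill a locus of codimension at most one in moduli. In this paper we compute the slope in a genus beyond that range.

\begin{theorem}\label{main}
The slope of $\mm_{14}$ is equal to $\frac{20}{3}$. It is attained by an effective $\mathbb Q$-divisor $\mathfrak D$ without boundary components, whose class is
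$$\mathfrak D\equiv 20\lambda-3\delta_0-\sum_{i=1}^7 b_i\delta_i, \qquad \mbox{with } b_i\geq 16 .$$
\end{theorem}

For comparison, the Brill--Noether divisors on $\mm_{14}$ have slope $34/5$, see \cite{EH1}. Theorem \ref{main} shows that the log canonical class $13\lambda-(2-\alpha)\delta$ on $\mm_{14}$ is effective exactly for $\alpha\geq 1/20$. It also gives the inequality $K_f^2\geq \frac{16}{3}\chi_f$ for all semistable fibrations of genus $14$ whose general fibre lies outside $\mathfrak D$.

The divisor $\mathfrak D$ comes from the syzygies of a vector bundle of rank two. For a globally generated bundle $E$ on a curve $C$, define $F_E$ by the exact sequence
$$0\longrightarrow E^{\vee}\longrightarrow H^0(C,E)^{\vee}\otimes \OO_C\longrightarrow F_E\longrightarrow 0 .$$
Suppose $E$ has rank $2$, canonical determinant and $8$ sections. Then $\bigwedge^3F_E$ has Euler characteristic zero, and it receives sections from the $56$-dimensional space $\bigwedge^3H^0(C,E)^{\vee}$. Our main geometric result is that there need be no others.

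\begin{theorem}\label{vanishing}
A general curve $C$ of genus $14$ carries a semistable, globally generated vector bundle $E$ of rank $2$, such that
$$\det(E)=K_C,\qquad h^0(C,E)=8,\qquad h^0\bigl(C,\textstyle\bigwedge^3F_E\bigr)=56 .$$
\end{theorem}

As an application we consider the spaces $\mm_{14,n}$ and the universal symmetric products $\cc_{14,n}:=\mm_{14,n}/\mathfrak S_n$. It was known that $\mm_{14,n}$ is uniruled for $n\leq 3$ and of general type for $n\geq 10$, see \cite{AB}, \cite{Lo}, \cite{F1}.

\begin{theorem}\label{pointed}
The space $\mm_{14,n}$ is of general type for $n\geq 8$, and $\cc_{14,n}$ is of general type for $8\leq n\leq 12$. Both $\mm_{14,7}$ and $\cc_{14,7}$ have non-negative Kodaira dimension.
\end{theorem}

\vskip 4pt
Let us outline the proofs. On a family of curves of genus $g$ equipped with bundles as in Theorem \ref{vanishing}, the locus where $\bigwedge^3F_E$ acquires an extra section has virtual class
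$$40\lambda-6\delta_0+(2g-28)\,v,$$
where $-v$ is the first Chern class of the bundle with fibres $H^0(C,E)$. Ordinarily one would have to push powers of $v$ forward to $\mm_g$. In genus $14$ the class $v$ drops out, and no intersection theory on moduli of bundles is needed. This gives the upper bound in Theorem \ref{main}.

The lower bound and Theorem \ref{vanishing} both start from Verra's theorem \cite{V} that a general curve $C$ of genus $14$ is linked, by five quadrics in $\PP^6$, to a curve $\Gamma$ of genus $8$. Four of these quadrics cut out a canonical surface, on which $C$ moves in a pencil of slope $20/3$. A point $p\in \Gamma$ determines a bundle $E$ on $C$, and we reduce Theorem \ref{vanishing} to the non-singularity of a $6\times 6$ matrix of residues. We then vary the embedding of $\Gamma$ until its quadrics acquire an extra base point, where the matrix has a pole. The polar part is the rank $6$ Pl\"ucker quadric attached to $p$ in Mukai's model $\Gamma=G(2,6)\cap \PP^7$, and it keeps its rank on $\PP^7$ because this intersection is transverse.

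\vskip 3pt
Several ingredients come from earlier work. The use of syzygies to produce divisors on $\mm_g$ goes back to \cite{HR}, \cite{FP} and \cite{F1}. Rank two bundles with canonical determinant serve the same purpose in \cite{FP}, \cite{FJP} and \cite{F2}, which are the papers closest to this one. Pencils on intersections of four quadrics were exploited in \cite{BV}, \cite{AB} and \cite{FV2}. The passage between quadrics and extensions is the method of \cite{GL}, and the link between Mukai's bundle and the quadrics through a paracanonical curve of genus $8$ appears in \cite{CFVV}.

We do not decide whether $\mathfrak D$ is irreducible or rigid. The cancellation above is particular to genus $14$, and our results leave the Kodaira dimensions of $\mm_{17}$ and $\mm_{18}$ open.

\section{An effective divisor on $\mm_{14}$}

We work over $\mathbb C$. Divisor classes have rational coefficients, and we write $\alpha\succeq\beta$ when $\alpha-\beta$ is the class of an effective $\mathbb Q$-divisor. In this section we deduce the upper bound for the slope from Theorem \ref{vanishing}. We need two elementary facts.

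\begin{lemma}\label{span}
Let $E$ be a torsion free sheaf of rank $2$ on an integral curve $X$, and let $V\subset H^0(X,E)$ be of dimension $8$. Assume that $\dim\bigl(V\cap H^0(X,N)\bigr)\leq 4$ for every subsheaf $N\subset E$ of rank one. Then $V$ generates $E$ generically. Moreover, an element of $\bigwedge^3V^{\vee}$ which maps to zero in $\bigwedge^3(V^{\vee}/E_x^{\vee})$ for general $x\in X$ is zero.
\end{lemma}

\begin{proof}
We claim that $V\to\bigoplus_{i=1}^4E_{x_i}$ is an isomorphism for general $x_1,\ldots,x_4$. If not, there is $0\leq j\leq 3$ such that, for a general effective divisor $D$ of degree $j$, the space $V(-D)$ has dimension $8-2j$ and generates a subsheaf of rank one. Let $N_D$ be the saturation of this subsheaf. For a general point $x$ we have $V(-D-x)\neq 0$, so $N_D$ does not change when one point of $D$ is replaced by $x$. Thus $N_D=N$ is independent of the general divisor $D$. General points impose independent conditions on $V\cap H^0(X,N)$, so this space has dimension $8-j\geq 5$, contrary to assumption.

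We can therefore write $V^{\vee}=\bigoplus_{i=1}^4E_{x_i}^{\vee}$ and choose a basis adapted to this decomposition. If a $3$-vector maps to zero in $\bigwedge^3(V^{\vee}/E_{x_i}^{\vee})$, each of its monomials has a factor from $E_{x_i}^{\vee}$. No monomial of degree $3$ does so for four values of $i$.
\end{proof}

For $x\in\mathbb R$ with fractional part $\{x\}$, we set $\sigma(x):=\{x\}(1-\{x\})$.

\begin{lemma}\label{convex}
Let $t_1,\ldots,t_6\in[0,1]$ have integral sum, and put $t_I:=\sum_{i\in I}t_i$. Then
$$\sum_{\#(I)=3}\sigma(t_I)\leq 6\sum_{i=1}^6\sigma(t_i).$$
\end{lemma}

\begin{proof}
The function $h(x):=\sigma(x)+x^2$ is the piecewise linear interpolation of $x^2$ at the integers, so it is convex. Fix $m\in\mathbb Z$. On the polytope $\{t\in[0,1]^6:\sum t_i=m\}$ we have $\sum_I t_I^2=6\sum t_i^2+4m^2$ and $\sum\sigma(t_i)=m-\sum t_i^2$. Hence
$$\sum_I\sigma(t_I)-6\sum_i\sigma(t_i)=\sum_I h(t_I)-4m^2-6m$$
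is convex there. The vertices of the polytope have integer coordinates, so this function vanishes at all of them.
\end{proof}

\begin{theorem}\label{upper}
Granting Theorem \ref{vanishing}, there is an effective $\mathbb Q$-divisor on $\mm_{14}$, without boundary components, of class $20\lambda-\sum_{i=0}^7b_i\delta_i$, where $b_0\geq 3$ and $b_i\geq \frac{16}{3}b_0$ for $i\geq 1$.
\end{theorem}

\begin{proof}
We write $g=14$. Let $\widetilde{\cM}\subset\mm_{g}$ be the open set of irreducible curves with at most one node and no non-trivial automorphisms. The classes $\lambda$ and $\delta_0$ form a basis of $\mathrm{Pic}(\widetilde{\cM})_{\mathbb Q}$, and $\kappa=12\lambda-\delta_0$. We shall freely discard closed subsets of codimension at least two from $\widetilde{\cM}$, together with their preimages.

By \cite{EH2}, a Brill--Noether locus with $\rho\leq -2$ has codimension at least two in $\cM_g$. We have $\rho(14,4,13)=-11$, and a general curve of genus $13$ has no $\mathfrak g^4_{13}$. So we may assume the following:
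\begin{equation}\label{bn}
\begin{array}{c}
\mbox{on a curve in $\widetilde{\cM}$, a torsion free sheaf of rank one}\\
\mbox{and degree at most $13$ has at most $4$ sections.}
\end{array}
\end{equation}

\noindent\emph{The family of bundles.} Theorem \ref{vanishing} provides a bundle on the geometric generic curve. The relative moduli space of semistable torsion free sheaves is proper over $\mm_g$, see \cite{P}. Hence there is a finite cover $B\to\widetilde{\cM}$, with $B$ smooth, such that this bundle extends to a flat family $\cE$ of semistable torsion free sheaves on the universal curve $\mathcal X\to B$. The fibres of $\mathcal X$ are integral. Thus, away from the nodes, $\det(\cE)$ differs from the relative dualizing sheaf $\omega$ by a line bundle from $B$. After a further finite base change this line bundle is a square, and by twisting $\cE$ we arrange that $\det(\cE)=\omega$.

Let $\sum_j n_jB_j$ be the pull-back of $\Delta_0$ to $B$. Along the nodes over $B_j$, the variety $\mathcal X$ has local equation $xy=t^{n_j}$. Let $\pi:\mathfrak X\to B$ be the associated twisted curve. This is the smooth stack with coarse space $\mathcal X$ which agrees with $\mathcal X$ away from the nodes and has charts $[\{uw=t\}/\mu_{n_j}]$ along them. A reflexive sheaf on $\mathfrak X$ is locally free outside codimension three, so after shrinking $\widetilde{\cM}$ we may treat it as a vector bundle.

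We extend $\cE$ from the complement of the nodes to a bundle on $\mathfrak X$, still denoted by $\cE$. This does not change its direct image on $B$, since the original sheaf is Cohen--Macaulay. Put
$$\cV:=\pi_*\cE\qquad\mbox{and}\qquad v:=-c_1(\cV).$$
We may assume that $\cV$ is locally free of rank $8$, and that each fibre $\cV_b$ injects into the space of sections of the corresponding semistable sheaf. By semistability and (\ref{bn}), Lemma \ref{span} applies to every $\cV_b$. We define a bundle $\cF$ of rank $6$ by the exact sequence
\begin{equation}\label{ev}
0\longrightarrow\cF^{\vee}\longrightarrow\pi^*\cV\longrightarrow\cE\longrightarrow\mathcal T\longrightarrow 0 .
\end{equation}
The support of $\mathcal T$ is finite over $B$ and misses the generic fibre, so it has codimension at least two. In particular, $\det(\cF)=\omega\otimes\pi^*\det(\cV)^{\vee}$.

\vskip 3pt
\noindent\emph{Two general formulas.} For a sheaf $\cG$ on $\mathfrak X$, set $\dd(\cG):=c_1(R\pi_*\cG)$. Suppose $\cG$ is a bundle of rank $r$, and let $e^{2\pi \sqrt{-1}\,t_{j1}},\ldots,e^{2\pi \sqrt{-1}\,t_{jr}}$ be the eigenvalues of a generator of $\mu_{n_j}$ on its fibre at a node over $B_j$. Grothendieck--Riemann--Roch for twisted curves (\cite{To}, see \cite{Ch} and \cite{Ts} for the explicit form) reads
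\begin{equation}\label{grr}
\dd(\cG)=r\lambda+\pi_*\Bigl(\ch_2(\cG)-\frac12c_1(\cG)\,c_1(\omega)\Bigr)-\epsilon(\cG),
\end{equation}
where $\epsilon(\cG):=\sum_j\frac{n_j}{2}\sum_{i=1}^r\sigma(t_{ji})\,[B_j]$. Note that $\epsilon(\cG^{\vee})=\epsilon(\cG)$. Relative duality identifies $(R^1\pi_*\cG)^{\vee}$ with $\pi_*(\cG^{\vee}\otimes\omega)$, so
\begin{equation}\label{dual}
c_1(\pi_*\cG)+c_1\bigl(\pi_*(\cG^{\vee}\otimes\omega)\bigr)\succeq\dd(\cG).
\end{equation}
The difference of the two sides is the class of the torsion of $R^1\pi_*\cG$.

\vskip 3pt
\noindent\emph{A lower bound for $\dd(\bigwedge^3\cF)$.} Since $\cE^{\vee}\otimes\omega=\cE$, formula (\ref{dual}) gives $-2v\succeq\dd(\cE)$. We also have $\dd(\pi^*\cV)=8\lambda+(g-1)v$ and $\dd(\mathcal T)\succeq 0$. From (\ref{ev}) we obtain $\dd(\cF^{\vee})\succeq 8\lambda+(g+1)v$. By (\ref{grr}) this becomes
\begin{equation}\label{ch2}
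\pi_*\ch_2(\cF)-\epsilon(\cF)\succeq 2\lambda-\frac{\kappa}{2}+2v .
\end{equation}
The splitting principle gives
$$c_1\bigl(\textstyle\bigwedge^3\cF\bigr)=10\,c_1(\cF),\qquad \ch_2\bigl(\textstyle\bigwedge^3\cF\bigr)=6\,\ch_2(\cF)+2\,c_1(\cF)^2 .$$
The groups $\mu_{n_j}$ act trivially on $\det(\cF)$, so $6\,\epsilon(\cF)\succeq\epsilon(\bigwedge^3\cF)$ by Lemma \ref{convex}. Using (\ref{grr}) and (\ref{ch2}), we find
\begin{equation}\label{low}
\begin{split}
\dd\bigl(\textstyle\bigwedge^3\cF\bigr)&\succeq 20\lambda+6\Bigl(2\lambda-\frac{\kappa}{2}+2v\Bigr)+2\bigl(\kappa+(4g-4)v\bigr)-5\bigl(\kappa+(2g-2)v\bigr)\\
&=32\lambda-6\kappa+(14-2g)v .
\end{split}
\end{equation}

\noindent\emph{An upper bound for $\dd(\bigwedge^3\cF)$.} By Lemma \ref{span}, no non-zero element of $\bigwedge^3\cV_b^{\vee}$ induces the zero section of $\bigwedge^3\cF$ on the fibre over $b$. Hence $\bigwedge^3\cV^{\vee}$ is a saturated subsheaf of $\pi_*\bigwedge^3\cF$. Both have rank $56$ by Theorem \ref{vanishing}, so they are equal. Furthermore,
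$$\bigl(\textstyle\bigwedge^3\cF\bigr)^{\vee}\otimes\omega=\textstyle\bigwedge^3\cF\otimes\pi^*\det(\cV).$$
Since $c_1(\bigwedge^3\cV^{\vee})=21v$, formula (\ref{dual}) yields
\begin{equation}\label{up}
-14v=21v+(21v-56v)\succeq\dd\bigl(\textstyle\bigwedge^3\cF\bigr).
\end{equation}

\noindent\emph{Conclusion.} Comparing (\ref{low}) and (\ref{up}), we get on $B$
$$6\kappa-32\lambda+(2g-28)v=40\lambda-6\delta_0\succeq 0 .$$
Push this divisor forward to $\widetilde{\cM}$, remove $\Delta_0$ if it occurs, rescale, and take the closure. The result is an effective $\mathbb Q$-divisor without boundary components, of class $20\lambda-\sum b_i\delta_i$ with $b_0\geq 3$. For any such divisor, \cite{FP} Theorem 1.1 gives $b_1\geq 12b_0-20$, as well as $b_i\geq(6i+18)b_0-20(i+1)$ for $2\leq i\leq 7$. As $20\leq\frac{20}{3}b_0$, all these bounds are at least $\frac{16}{3}b_0$.
\end{proof}

\begin{remark}
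The proof describes the support of this divisor. Over the general point $[C]$ of each of its components, some bundle $E$ in the family either has a ninth section, or is not globally generated, or satisfies $h^0(C,\bigwedge^3F_E)>56$.
\end{remark}

\section{A sweeping curve on $\mm_{14}$}\label{link}

From now on, $\Gamma$ is a general curve of genus $8$. We call $\Lambda\in\mathrm{Pic}^{14}(\Gamma)$ \emph{admissible} if it is non-special and very ample. In this case we put $U:=H^0(\Gamma,\Lambda)$ and regard $\Gamma$ as a curve in the space $\PP^6$ of lines in $U^{\vee}$. We use the same letter for a point of $\PP^6$ and for a vector representing it.

By \cite{GL}, a very ample non-special line bundle of degree at least $2g+1-\mathrm{Cliff}$ is normally generated. Since $\mathrm{Cliff}(\Gamma)=3$, the curve $\Gamma\subset\PP^6$ is projectively normal, and the space $I_2(\Gamma)$ of quadrics containing it has dimension $7$. Let $Y$ be the blow-up of $\PP^6$ along $\Gamma$, with hyperplane class $H$ and exceptional divisor $J$. We view $I_2(\Gamma)$ as a space of sections of $\OO_Y(2H-J)$.

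\begin{theorem}[Verra \cite{V}]\label{verra}
For a general pair $(\Gamma,\Lambda)$, the curve $\Gamma$ is cut out scheme-theoretically by quadrics. If $q_1,\ldots,q_7$ is a general basis of $I_2(\Gamma)$, then
$$\{q_1=\cdots=q_5=0\}=\Gamma\cup C$$
is a nodal curve, where $C$ is smooth and irreducible of degree $18$ and genus $14$. The curves $C$ obtained in this way dominate $\cM_{14}$.
\end{theorem}

We record some consequences. Set $L:=\OO_C(1)$ and $Z:=C\cap\Gamma$. Adjunction gives $K_C=L^{3}(-Z)$. Thus $\deg(Z)=28$, and
$$A:=K_C\otimes L^{\vee}=L^2(-Z)$$
has degree $8$. The quadrics $q_6,q_7$ induce sections of $A$ with no common zero. Being linked to $\Gamma$, the curve $C$ is arithmetically Cohen--Macaulay. It follows by Riemann--Roch that $H^0(C,L)=U$, that $h^0(C,A)=2$, and that $\dim I_2(C)=28-23=5$. So $I_2(C)$ is spanned by the regular sequence $q_1,\ldots,q_5$, and it has no linear syzygies.

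\begin{proposition}\label{pencil}
A general curve of genus $14$ is a fibre of a morphism $f:\widetilde S\to\PP^1$ from a smooth projective surface, such that all fibres are reduced and connected with ample dualizing sheaf, and
$$\deg f_*\omega_f=21,\qquad c_1(\omega_f)^2=112 .$$
\end{proposition}

\begin{proof}
In the situation of Theorem \ref{verra}, put $D:=2H-J$. The quadrics define a morphism $\phi:Y\to\PP^6$, and $C$ is the preimage of a general line. Therefore $H\cdot D^5=18$, $J\cdot D^5=28$ and $D^6=8$. In particular $\phi$ is generically finite, and its ramification divisor has class $K_Y+7D=7H-3J$.

We claim that $\phi$ contracts no divisor. A contracted prime divisor has intersection number zero with $D^5$. So it differs from $J$, and its class $aH-bJ$ satisfies $a>0$ and $18a=28b$. This forces $a\geq 14$. But the divisor is a component of the ramification divisor, so $a\leq 7$, a contradiction.

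It follows that the points of $\PP^6$ with infinite fibre form a locus of dimension at most $3$. For a general plane $\Pi$, the surface $S:=\phi^{-1}(\Pi)$ is thus smooth and finite over $\Pi$. Four general sections of the globally generated rank $5$ bundle $N^{\vee}_{\Gamma/\PP^6}(2)$ are everywhere independent. Hence $S$ maps isomorphically onto a smooth intersection of four quadrics in $\PP^6$, and $K_S=H$, $K_S^2=16$, $\chi(\OO_S)=8$.

Pull back a general pencil of lines in $\Pi$ and blow up its $8$ base points, to obtain $f:\widetilde S\to\PP^1$. No line of the pencil lies in the branch curve, so the fibres are reduced. They are ample divisors on $S$, hence connected, and their dualizing sheaves are restrictions of the ample class $H+D$. Finally,
$$\deg f_*\omega_f=\chi(\OO_S)+13=21,\qquad c_1(\omega_f)^2=(16-8)+8\cdot 13=112 .\qedhere$$
\end{proof}

\noindent\emph{Proof of Theorem \ref{main}, granting Theorem \ref{vanishing}.}
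Let $\mathcal U$ be the stack of reduced connected curves of arithmetic genus $14$ with planar singularities and ample dualizing sheaf. The deformation space of such a curve is smooth over the product of the deformation spaces of its singularities. Thus $\mathcal U$ is smooth, and the complement of the open substack of stable curves has codimension at least two.

The line bundles $\lambda_k:=\det R\pi_*\omega^{k}$ are defined on all of $\mathcal U$, and on stable curves we have $\lambda=\lambda_1$ and $\delta=13\lambda_1-\lambda_2$. Suppose that $a\lambda-b\delta$ is effective, with $a,b>0$. After scaling, we get a non-zero section of $(a-13b)\lambda_1+b\lambda_2$, which extends to $\mathcal U$. It does not vanish identically on a general pencil from Proposition \ref{pencil}. On that pencil $\deg\lambda_1=21$ and $\deg\lambda_2=21+112=133$, hence $21a-140b\geq 0$. This proves $s(\mm_{14})\geq\frac{20}{3}$.

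For the divisor of Theorem \ref{upper}, the class $20\lambda-b_0\delta$ is effective. Therefore $b_0=3$, and the theorem follows.
\hfill$\Box$

\section{The Mukai bundle in genus $8$}

We use the following results from \cite{Mu}. On $\Gamma$ there is a unique stable bundle $E_\Gamma$ of rank $2$ with canonical determinant and at least six sections. The space $V_\Gamma:=H^0(\Gamma,E_\Gamma)$ has dimension $6$ and generates $E_\Gamma$. The induced map embeds $\Gamma$ as a transverse linear section $G(2,V_\Gamma^{\vee})\cap\PP^7$.

If $\mathcal S$ is the tautological subbundle on $G(2,6)$, Bott's theorem shows that $\mathrm{Sym}^2\mathcal S^{\vee}(-j)$ is acyclic for $1\leq j\leq 7$. The Koszul resolution of $\Gamma$ then gives
\begin{equation}\label{petri}
\mathrm{Sym}^2V_\Gamma\cong H^0(\Gamma,\mathrm{Sym}^2E_\Gamma).
\end{equation}

We also recall the standard description of extensions. For a line bundle $M$ on a smooth curve, an extension of $M$ by $K\otimes M^{\vee}$ is given by an element $e\in H^0(M^2)^{\vee}$. Its coboundary $H^0(M)\to H^0(M)^{\vee}$ is the symmetric form $(u,u')\mapsto e(uu')$. The subsheaf $M(-x)$ lifts to the extension exactly when $e$ is a multiple of the evaluation at $x$.

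\begin{proposition}\label{special}
There is an admissible $\Lambda_0\in\mathrm{Pic}^{14}(\Gamma)$ for which the base scheme of $I_2(\Gamma)$ on $Y$ is a single reduced point $z_0\notin J$. Moreover, if $N:=K_\Gamma\otimes\Lambda_0^{\vee}$, then evaluation at $z_0$ is the class $e_0\in H^0(\Gamma,\Lambda_0^2)^{\vee}$ of an extension
\begin{equation}\label{ext}
0\longrightarrow N\longrightarrow E_\Gamma\longrightarrow\Lambda_0\longrightarrow 0 .
\end{equation}
\end{proposition}

\begin{proof}
The set of $N\in\mathrm{Pic}^0(\Gamma)$ with $\mathrm{Hom}(N,E_\Gamma)\neq 0$ is the zero locus of a section of a line bundle of class $2\theta$, so it has dimension at least $7$. Each of the following conditions defines a subset of $\mathrm{Pic}^0(\Gamma)$ of dimension at most $6$:
\begin{enumerate}
\item[(a)] $N(D)$ is effective for some effective divisor $D$ of degree $3$;
\item[(b)] $N(D)$ lies in the finite set $W^1_5(\Gamma)$ for some effective $D$ of degree $5$;
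\item[(c)] $N(x)$ is a subbundle of $E_\Gamma$ for some $x\in\Gamma$.
\end{enumerate}
Only (c) needs an argument. Let $N_1\subset E_\Gamma$ be a subbundle of degree one. If $N_1^2$ is effective, then $N_1$ lies in a fixed surface. Otherwise the tangent space $H^0(K_\Gamma\otimes N_1^{-2})$ to the Quot scheme has dimension $5$. So $N_1$ depends on at most five parameters.

Fix $N$ with $\mathrm{Hom}(N,E_\Gamma)\neq 0$ satisfying none of (a), (b), (c), and set $\Lambda_0:=K_\Gamma\otimes N^{\vee}$. This bundle is admissible because (a) fails. Let $D$ be effective of degree $d$. Since $\Gamma$ has no $\mathfrak g^2_7$, the number $h^0(N(D))$ is at most $0$, $1$, $2$ when $d\leq 3$, $5$, $7$ respectively. Hence
\begin{equation}\label{five}
h^0\bigl(N(D)\bigr)+h^0\bigl(\Lambda_0(-D)\bigr)=2h^0\bigl(N(D)\bigr)+7-d\leq 5\qquad\mbox{for } 2\leq d\leq 7 .
\end{equation}

By stability, a non-zero map $N\to E_\Gamma$ has at most six zeros. By (\ref{five}) it has at most one, and since (c) fails it has none. This gives (\ref{ext}). It also shows that $\mathrm{Hom}(N,E_\Gamma)=\mathbb C$, because $\deg(K_\Gamma\otimes N^{-2})>0$ and so any two such maps are dependent at some point.

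The symmetric form on $U$ given by the class $e_0$ of (\ref{ext}) has kernel $V_\Gamma$, hence rank one. Thus $e_0=z_0^2$, where $z_0\in U^{\vee}$ lies on all quadrics in $I_2(\Gamma)$ and $V_\Gamma=z_0^{\perp}$. We have $z_0\notin\Gamma$, for otherwise $\Lambda_0(-z_0)$ would destabilize $E_\Gamma$. It remains to determine the base scheme.

\vskip 3pt
\noindent (i) \emph{Base points outside $J$.} Let $z\notin\Gamma$ lie on all quadrics in $I_2(\Gamma)$. Then $z^2$ defines an extension of $\Lambda_0$ by $N$ with six sections. A line subbundle of degree at least $7$ has the form $\Lambda_0(-D)$ with $\deg(D)\leq 7$, and (\ref{five}) forces $\deg(D)\leq 1$. This is impossible, since $z\notin\Gamma$. The extension is therefore stable, hence isomorphic to $E_\Gamma$. As $\mathrm{Hom}(N,E_\Gamma)=\mathbb C$, its class is proportional to $e_0$, so $z=z_0$.

\vskip 3pt
\noindent (ii) \emph{Base points on $J$.} Such a point is given by $x\in\Gamma$ and a vector $y\in U^{\vee}$ not on the tangent line to $\Gamma$ at $x$, with the property that $xy\in\mathrm{Sym}^2U^{\vee}$ annihilates $I_2(\Gamma)$. Regard $xy$ as a functional on $H^0(\Lambda_0^2)$. By the condition on $y$, it is non-zero on $H^0(\Lambda_0^2(-2x))$. It vanishes on all products of two sections of $\Lambda_0(-x)$. We obtain a non-split extension of $\Lambda_0(-x)$ by $N(x)$ with six sections. By (\ref{five}) this bundle is stable, so it is $E_\Gamma$. Then (c) holds, a contradiction.

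\vskip 3pt
\noindent (iii) \emph{Reducedness at $z_0$.} Suppose that $z_0y$ annihilates $I_2(\Gamma)$. Then $(z_0+\varepsilon y)^2$ defines an extension of $\Lambda_0$ by $N$ over the dual numbers, whose coboundary has a free kernel of rank $6$. This is a first order deformation of $E_\Gamma$ with fixed determinant, to which all sections lift. Its class in $H^1(\mathrm{ad}\,E_\Gamma)=H^0(\mathrm{Sym}^2E_\Gamma)^{\vee}$ therefore annihilates $\mathrm{Sym}^2V_\Gamma$, and by (\ref{petri}) the deformation is trivial. Since $\mathrm{Hom}(N,E_\Gamma)=\mathbb C$, the extension class must be a unit multiple of $z_0^2$. Hence $y\in\mathbb Cz_0$.
\end{proof}

\vskip 3pt
Now let $\Lambda$ be any admissible bundle, and let $Q:=T_{\PP^6}(-1)$, with fibres $Q_x=U^{\vee}/\mathbb Cx$. To a point $p\in\Gamma$ we attach a section of $(\bigwedge^2Q)(2)$, as follows. Put $U_p:=H^0(\Gamma,\Lambda(-p))$ and choose $\alpha_p\in H^0(\Gamma,\Lambda(p))$ with a pole at $p$. By projective normality, there is a linear map $\zeta_p:U\to\mathrm{Sym}^2U$ such that
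$$\zeta_p(u)_{|\Gamma}=\alpha_p\,u\qquad\mbox{for all } u\in U_p .$$
We view $\zeta_p$ as a quadratic map $x\mapsto\zeta_p(x)$ from $U^{\vee}$ to itself. By construction,
\begin{equation}\label{inspan}
\zeta_p(x)\in\langle x,p\rangle\qquad\mbox{for all } x\in\Gamma-\{p\}.
\end{equation}
Consequently, the section
$$\eta_p:=p\wedge\zeta_p\in H^0\bigl(\PP^6,(\textstyle\bigwedge^2Q)(2)\bigr)$$
vanishes along $\Gamma$. When $\Lambda=\Lambda_0$ we have $Q_{z_0}=V_\Gamma^{\vee}$, and the values of these sections at $z_0$ recover Mukai's embedding.

\begin{proposition}\label{pluecker}
Let $\Lambda=\Lambda_0$. For every $p\in\Gamma$, the vector $\eta_p(z_0)\in\bigwedge^2V_\Gamma^{\vee}$ is non-zero and represents the point $p\in G(2,V_\Gamma^{\vee})$. Given $p_0\in\Gamma$, there exist $p_1,\ldots,p_6\in\Gamma$ for which the matrix
$$\bigl(\eta_{p_0}(z_0)\wedge\eta_{p_i}(z_0)\wedge\eta_{p_j}(z_0)\bigr)_{1\leq i,j\leq 6}$$
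is non-singular.
\end{proposition}

\begin{proof}
Let $u\in V_\Gamma\cap U_p$. The functional $\zeta_p(z_0)$ takes the value $e_0(\alpha_pu)$ on $u$. Twist (\ref{ext}) by $\OO_\Gamma(-p)$. The coboundary sends $u$ to the functional $w\mapsto e_0(uw)$ on $H^0(\Lambda_0(p))=U\oplus\mathbb C\alpha_p$, and this functional vanishes on $U$ because $u\in V_\Gamma$. Thus $e_0(\alpha_pu)=0$ if and only if $u\in H^0(E_\Gamma(-p))$. The common kernel of $p$ and $\zeta_p(z_0)$ on $V_\Gamma$ is therefore the $4$-dimensional space $H^0(E_\Gamma(-p))$, which proves the first statement.

The symmetric form $(\eta,\eta')\mapsto\eta_{p_0}(z_0)\wedge\eta\wedge\eta'$ on $\bigwedge^2V_\Gamma^{\vee}$ has rank $6$. Its kernel is the affine tangent space $T$ to the Grassmannian at $p_0$. The vectors $\eta_p(z_0)$ span the linear space $\PP^7$ cutting out $\Gamma$. By transversality at $p_0$, they span $\bigwedge^2V_\Gamma^{\vee}/T$. It suffices to choose six of them which form a basis of this quotient.
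\end{proof}

\section{Rank two bundles on a general curve of genus $14$}

Keep $\Gamma$ fixed, and let $\mathcal P$ be the variety parametrizing the following data: an admissible bundle $\Lambda$, a basis of $U$, a basis $q_1,\ldots,q_7$ of $I_2(\Gamma)$, vectors $p_0,\ldots,p_6$ representing points of $\Gamma$, and choices of $\alpha_{p_i}$ and $\zeta_{p_i}$. It is smooth and irreducible, being a tower of fibre bundles over an open subset of $\mathrm{Pic}^{14}(\Gamma)\times\Gamma^7$. For $1\leq i,j\leq 6$ we consider the septic
$$G_{ij}:=\eta_{p_0}\wedge\eta_{p_i}\wedge\eta_{p_j}\in H^0\bigl(\PP^6,\det(Q)(6)\bigr)=H^0\bigl(\PP^6,\OO(7)\bigr).$$

Let $\mathcal P^{\circ}\subset\mathcal P$ be the open set where the divisors on $Y$ given by $q_1,\ldots,q_6$ meet transversally, in a finite set $\Sigma$ disjoint from $J$. By Theorem \ref{verra}, at a general point of $\mathcal P^{\circ}$ the quadric $q_7$ has no zero on $\Sigma$. With $\Omega$ the standard generator of $K_{\PP^6}(7)$, we define rational functions on $\mathcal P^{\circ}$ by
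\begin{equation}\label{res}
\tau_{ij}:=\sum_{z\in\Sigma}\mathrm{Res}_z\,\frac{(G_{ij}/q_7)\,\Omega}{q_1\cdots q_6}\,.
\end{equation}
In affine coordinates, the term of $z$ is the value at $z$ of $G_{ij}/q_7$, divided by the Jacobian determinant of $q_1,\ldots,q_6$.

\begin{proposition}\label{matrix}
At a general point of $\mathcal P$, the matrix $(\tau_{ij})$ is non-singular.
\end{proposition}

\begin{proof}
Let $o\in\mathcal P$ be given by $\Lambda_0$, by points $p_0,\ldots,p_6$ as in Proposition \ref{pluecker}, and by a general basis of quadrics. By Proposition \ref{special} and Bertini's theorem, $o\in\mathcal P^{\circ}$. The set $\Sigma$ contains $z_0$, and $q_7$ vanishes at no other point of $\Sigma$.

For $t$ in an analytic neighbourhood of $o$, the points of $\Sigma$ vary holomorphically. Let $z_0(t)$ be the one specializing to $z_0$, and let $h(t)$ be the value of $q_7$ at $z_0(t)$ in an affine chart. Then $h(o)=0$, but $h$ is not identically zero. All terms of (\ref{res}) other than that of $z_0(t)$ are holomorphic at $o$. Hence $h\,\tau_{ij}$ is holomorphic at $o$, with value $c\cdot G_{ij}(z_0)$, where $c\neq 0$ does not depend on $i$ and $j$. By Proposition \ref{pluecker}, the function $\det(h\,\tau_{ij})$ does not vanish at $o$.
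\end{proof}

\noindent\emph{Proof of Theorem \ref{vanishing}.}
Take a general point of $\mathcal P$. Let $C$, $L$, $A$, $Z$ be as in Section \ref{link}, so that $C$ is a general curve of genus $14$. Write $p:=p_0$. As $p\notin C$, the quotient $Q_p:=Q_{|C}/\OO_C\cdot p$ is a bundle of rank $5$, and
$$0\longrightarrow L^{\vee}\longrightarrow U_p^{\vee}\otimes\OO_C\longrightarrow Q_p\longrightarrow 0 .$$
By (\ref{inspan}), the section of $Q_p\otimes L^2$ induced by $\zeta_p$ vanishes on $Z$. It therefore defines a section $\zeta\in H^0(C,Q_p\otimes A)$.

\vskip 3pt
\noindent\emph{Construction of $E$.} Set $W:=H^0(C,A)$ and consider the sequence
\begin{equation}\label{bpf}
0\longrightarrow A^{\vee}\longrightarrow W^{\vee}\otimes\OO_C\longrightarrow A\longrightarrow 0 .
\end{equation}
Its push-out along $\zeta:A^{\vee}\to Q_p$ is an extension
\begin{equation}\label{F}
0\longrightarrow Q_p\longrightarrow F\longrightarrow A\longrightarrow 0 .
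\end{equation}
Put $V:=U_p\oplus W$, and let $E^{\vee}$ be the kernel of the natural surjection $V^{\vee}\otimes\OO_C\to F$. The snake lemma gives
\begin{equation}\label{E}
0\longrightarrow A\longrightarrow E\longrightarrow L\longrightarrow 0 .
\end{equation}
Thus $\det(E)=K_C$. The space $V$ is a generating subspace of $H^0(C,E)$, which contains $H^0(C,A)$ and maps onto $U_p\subset H^0(C,L)$.

\vskip 3pt
\noindent\emph{Sections of $\bigwedge^3F$.} From (\ref{F}) we obtain
$$0\longrightarrow\textstyle\bigwedge^3Q_p\longrightarrow\bigwedge^3F\longrightarrow\bigwedge^2Q_p\otimes A\longrightarrow 0 .$$
The outer terms are Serre dual to each other, so the coboundary is a bilinear form $\beta$ on $H^0(\bigwedge^2Q_p\otimes A)$. Since $\bigwedge^3Q_p=\bigwedge^2Q_p^{\vee}\otimes L$, we have
$$H^0\bigl(\textstyle\bigwedge^3Q_p\bigr)=\mathrm{Ker}\bigl\{\bigwedge^2U_p\otimes U\longrightarrow U_p\otimes H^0(C,L^2)\bigr\}.$$
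Because $I_2(C)$ has no linear syzygies, the kernel of $\bigwedge^2U\otimes U\to U\otimes H^0(C,L^2)$ is $\bigwedge^3U$. This meets $\bigwedge^2U_p\otimes U$ in $\bigwedge^3U_p$, so $h^0(\bigwedge^3Q_p)=20$. As $\chi(\bigwedge^3Q_p)=6\cdot 18-10\cdot 13=-22$, we find $h^0(\bigwedge^2Q_p\otimes A)=42$. Therefore
\begin{equation}\label{count}
h^0\bigl(C,\textstyle\bigwedge^3F\bigr)=62-\mathrm{rk}(\beta).
\end{equation}

Let $\xi\in H^1(C,A^{-2})$ be the class of (\ref{bpf}). Up to a scalar, it is represented by the \v{C}ech cocycle $1/(q_6q_7)$, where $q_6,q_7$ are viewed as sections of $A$. The class of (\ref{F}) is $\zeta\cdot\xi$. Hence, up to a fixed non-zero scalar,
$$\beta(\eta,\eta')=\sum_{z\in\Sigma}\mathrm{Res}_z\,\frac{\zeta\wedge\eta\wedge\eta'}{q_6\,q_7}\,.$$
Here $\zeta\wedge\eta\wedge\eta'$ is a section of $L\otimes A^3=K_C\otimes A^2$, and $\Sigma$ is the zero divisor of $q_6\in H^0(C,A)$.

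The sections $\eta_{p_i}$ vanish along $\Gamma$, so they induce sections $\overline\eta_i$ of $\bigwedge^2Q_p\otimes A$. The product $\zeta\wedge\overline\eta_i\wedge\overline\eta_j$ is the restriction of $G_{ij}$, regarded as a section of $L^7(-3Z)$. By adjunction it corresponds to the Poincar\'e residue of $G_{ij}\,\Omega/(q_1\cdots q_5)$ along $C$. Thus the matrix $\bigl(\beta(\overline\eta_i,\overline\eta_j)\bigr)$ is a non-zero multiple of $(\tau_{ij})$. Proposition \ref{matrix} gives $\mathrm{rk}(\beta)\geq 6$, and (\ref{count}) gives $h^0(C,\bigwedge^3F)\leq 56$.

\vskip 3pt
\noindent\emph{The remaining properties.} Suppose (\ref{E}) splits. Since $V\supset H^0(C,A)$, the space $V$ then splits compatibly, so (\ref{F}) splits and $\beta=0$, a contradiction. Hence the class of (\ref{E}) is non-zero. As $\mathrm{Sym}^2U\to H^0(C,L^2)$ is surjective, the coboundary of (\ref{E}) is non-zero too. It follows that $H^0(C,E)=V$ and $F=F_E$.

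Suppose $E$ is not semistable. Then it has a subbundle $L(-D)$ with quotient $A(D)$, where $D$ is effective of degree $1\leq d\leq 4$, and
$$8\leq h^0\bigl(A(D)\bigr)+h^0\bigl(L(-D)\bigr)=2h^0\bigl(A(D)\bigr)+5-d .$$
The curve $C$ has neither a $\mathfrak g^2_{11}$ nor a $\mathfrak g^3_{12}$, so this forces $d=1$ and $h^0(A(D))=2$. Then $A(D)$ has a base point, although it is a quotient of the globally generated bundle $E$. So $E$ is semistable.

Finally, $C$ has no $\mathfrak g^4_{13}$, so Lemma \ref{span} applies to $E$ and shows that $h^0(C,\bigwedge^3F)\geq 56$. This completes the proof of Theorem \ref{vanishing}, and with it that of Theorem \ref{main}.
\hfill$\Box$

\section{The Kodaira dimension of $\mm_{14,n}$}

We use the notation of \cite{FV1} for divisor classes on $\mm_{g,n}$. In particular, $\delta_{0:c}$ is the sum of the classes $\delta_{0:T}$ with $\#(T)=c$. The class $\psi:=\psi_1+\cdots+\psi_n$ is big and nef. Let $\varphi:\mm_{14,n}\to\mm_{14}$ be the forgetful map and $\varpi:\mm_{14,n}\to\cc_{14,n}$ the quotient map. By \cite{FV1} Section 1,
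\begin{equation}\label{can}
\varpi^*K_{\cc_{14,n}}\equiv 13\lambda+\psi-2\delta_{\mathrm{irr}}-2\sum_{i,T}\delta_{i:T}-\delta_{1:\emptyset}-\delta_{0:2}.
\end{equation}
By \cite{FV1} Theorem 1.1, pluricanonical forms on the smooth locus of $\cc_{14,n}$ extend to any resolution.

\vskip 3pt
\noindent\emph{Proof of Theorem \ref{pointed}.}
Let $a_1,\ldots,a_n$ be positive integers with sum $14$, and put $a_T:=\sum_{j\in T}a_j$. The condition $h^0(C,\OO_C(\sum a_jx_j))\geq 2$ gives Logan's effective class
$$-\lambda+\sum_{j=1}^n\binom{a_j+1}{2}\psi_j-\sum_{i,T}\binom{|a_T-i|+1}{2}\delta_{i:T},$$
see \cite{Lo}. It is the pull-back of the divisor $\overline{\mathcal D}_{14}$ of \cite{FV1} under a map $\mm_{14,n}\to\mm_{14,14}$ which attaches rational tails.

For $7\leq n\leq 12$, take $14-n$ of the weights equal to $2$ and the others equal to $1$, then average over $\mathfrak S_n$. We obtain an effective class
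$$D_n\equiv-\lambda+u\,\psi-\sum_{c=2}^n w_c\,\delta_{0:c}-\cdots,$$
where the omitted terms involve only the classes $\delta_{i:T}$ with $i\geq 1$, with non-positive coefficients. Here $w_c\geq w_2$ for all $c$, and
$$u=\frac{28-n}{n},\qquad w_2=3u+\frac{(13-n)(14-n)}{n(n-1)}>3u .$$
Let $t$ be a rational number with $t\,w_2\geq 3$. From (\ref{can}) and Theorem \ref{main} we get
$$\varpi^*K_{\cc_{14,n}}\succeq\frac23\,\varphi^*\mathfrak D+t\,D_n+\Bigl(t-\frac13\Bigr)\lambda+(1-tu)\,\psi .$$

For $n=7$ we have $u=3$, and the choice $t=1/3$ shows that $K_{\cc_{14,7}}$ is effective. For $8\leq n\leq 12$ we have $u<3$, and any $t$ slightly smaller than $1/u$ shows that $K_{\cc_{14,n}}$ is big. The same conclusions on the Kodaira dimension follow for the finite covers $\mm_{14,n}$. Finally, if $\mm_{14,n}$ is of general type, then so is $\mm_{14,n+1}$, see \cite{Lo}.
\hfill$\Box$

\end{document}
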